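\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\spn}{span}

\title{Exact Semi-Streaming Matroid Intersection in $\tO(r^{2/3})$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a largest common independent set of two matroids can be found in $\tO(r^{2/3})$ passes over the ground set with $\tO(r)$ words of memory. Here $r$ is the size of the answer, and $\tO$ hides factors polylogarithmic in the size $n$ of the ground set. The classical augmenting-path method takes $\tO(r)$ passes. To our knowledge, no sublinear bound was known for general matroids, and the best published bound for the special case of bipartite matching on $N$ vertices is $N^{3/4+o(1)}$ [AJJST, SODA'22].

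We also give a $(1-\eps)$-approximation algorithm, for weighted instances too, with $O(\eps^{-1}\log n)$ passes and $O(r\log n)$ words. This removes the factor $1/\eps$ from the memory used by adaptive sparsification [Quanrud, ICALP'24]. Both algorithms are randomized and run in polynomial time.
\end{abstract}

\section{Introduction}

\textsf{\textbf{Semi-Streaming Matroid Intersection}} is the following problem.
\emph{The $n$ elements of two matroids $\cM_1=(V,\cI_1)$ and $\cM_2=(V,\cI_2)$ arrive as a stream, which can be read repeatedly. Independence may be tested only for sets made up of stored elements and the element being read. Find a largest set in $\cI_1\cap\cI_2$, in as few passes as possible, with $\tO(r)$ words of memory, where $r$ is the size of that set.}\footnote{Elements have identifiers in $[n]$, and their order is arbitrary. A word holds one element or $O(\log n)$ bits. We count all memory, including random seeds and the working space used between passes.}

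For matroids defined on a graph, the tests can often be answered from the stored edges. The problem thus includes bipartite matching and rainbow forests in the usual graph streaming model. We ask whether it can be solved exactly in polynomially fewer passes than there are elements in the answer.

\paragraph{Previous work.}
The greedy algorithm gives a $1/2$-approximation in one pass, and Garg, Jordan and Svensson \cite{GJS21} nearly match this with weights. Terao \cite{Ter25} obtains $2/3-\eps$ deterministically in $O(1/\eps)$ passes. Quanrud's adaptive sparsification \cite{Qua24}, which extends Assadi's matching algorithm \cite{Ass24}, gives $1-\eps$ in $O(\eps^{-1}\log n)$ rounds, each storing a sample of $O(\eps^{-1}r\log n)$ elements. Auctions are another route to $1-\eps$ \cite{BT25,HK26}, and Huang and Kobayashi \cite{HK26} recently used one to obtain a constant number of passes for fixed $\eps$.

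For the exact problem, one pass performs one step of a breadth-first search in the exchange graph. Successive shortest augmenting paths have total length $O(r\log r)$ \cite{Cun86}, so $O(r\log r)$ passes suffice. We know of no $O(r^{1-\delta})$ bound for general matroids. For bipartite matching on $N$ vertices, Assadi, Jambulapati, Jin, Sidford and Tian \cite{AJJST22} achieve $N^{3/4+o(1)}$ passes. They run an approximation algorithm with polynomially small $\eps$, and find each remaining path with the reachability algorithm of Jambulapati, Liu and Sidford \cite{JLS19}. Their approximation algorithm relies on the matching polytope having one constraint per vertex. Adaptive sparsification cannot replace it, because its samples do not fit in memory for such $\eps$.

\paragraph{Our results.}
Our first result is an approximation algorithm whose memory does not depend on $\eps$.\footnote{W.h.p.\ means with probability at least $1-n^{-c}$, for any chosen constant $c$. Weights are nonnegative and fit in a word.}

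\begin{theorem}[Approximation algorithm]\label{thm:approx}
For $\eps\in[1/n,1]$, there is a randomized algorithm that w.h.p.\ finds a common independent set of size at least $(1-\eps)r$, using $O(\eps^{-1}\log n)$ passes and $O(r\log n)$ words. The same bounds hold for a $(1-\eps)$-approximation to the maximum-weight common independent set.
\end{theorem}

Together with a new way of finding the remaining augmenting paths, this gives our main result.

\begin{theorem}[Exact algorithm]\label{thm:exact}
There is a randomized algorithm that w.h.p.\ finds a largest common independent set, using $O(r^{2/3}\log^{9/2}n)$ passes and $O(r\log^4 n)$ words.
\end{theorem}

\begin{remark}
All our algorithms take polynomial time. We have not tried to optimize the time or the logarithmic factors.
\end{remark}

\subsection{Technical Overview}

A related technique appears in Blikstad's work on the query complexity of matroid intersection \cite{Bli21}. Its three-layer refinement scans the elements outside the current solution $S$ and tests each one against the neighboring layers of $S$ in \emph{both} matroids. The analysis can then be carried out on $S$ alone, which replaces $n$ by $r$. Our analysis is similar in this respect, and we adopt the division of the exact problem into an approximate part and a few last paths \cite{BBMN21,Bli21}.

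\paragraph{Approximation algorithm.}
We make a layering of $S$ the \emph{entire} state of the algorithm. The position of any other element is recomputed when it arrives, by testing it against the layers in both matroids. Only the elements that fit tightly between two layers matter in a phase. If these could be stored, a phase would take one pass, but there may be $\Omega(n)$ of them.

We therefore give each element a random length between $0$ and about $\log n$, with exponentially growing probabilities. For a fixed state, an element is then essentially as likely to contradict the layering as to be tight. Since the state lives on $S$, there are only $n^{O(r)}$ states. A union bound shows that \emph{every} valid state has only $O(r\log n)$ tight elements.

The update within a phase is the weight-splitting step of Frank \cite{Fra81} in the form given by Huang, Kakimura and Kamiyama \cite{HKK16}. Union bounds over dual solutions appear in \cite{Ass24,Qua24}, and exponential shifts are used to limit near-ties in \cite{MPX13}.

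\paragraph{Exact algorithm.}
Finishing with \cite{JLS19}, as in \cite{AJJST22}, would give the exponent $3/4+o(1)$. To do better, we use that the exchange graph has $k=r-|S|$ \emph{disjoint} augmenting paths. They cannot in general be applied together, but their existence lets us find one of them in $\tO(\sqrt{r/k})$ passes. Switching over at $k=r^{1/3}$ gives $\tO(r/k+\sqrt{rk})=\tO(r^{2/3})$ passes.

The path algorithm tries to build a fractional vertex cut cheaper than the $k$ paths allow, and it can fail only by storing a path. It again stores just the tight arcs under random lengths. Now, however, it judges tightness at a predicted next point, as in optimistic online learning \cite{RS13}, and pays only for the prediction error. The error is measured in a norm built from a logarithmic barrier and expander decompositions. We also use Clarkson-style sampling \cite{Cla95}, and cycle cancelling to save memory as in \cite{AJJST22}.

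\section{Preliminaries}

For a function $w$ and a set $I$, we write $w(I)=\sum_{x\in I}w(x)$. The span in $\cM_i$ is denoted by $\spn_i$. Elements that are loops in either matroid are skipped on arrival, and we assume $n\ge2$ and $r\ge1$. One greedy pass gives a number $g$ with $g\le r\le 2g$, which we use to set parameters.

\subsection*{The Exchange Graph}

\begin{definition}[Exchange graph]
For $S\in\cI_1\cap\cI_2$, the graph $G(S)$ has vertex set $V\cup\{s,t\}$. For $a\in S$ and $x\notin S$, it has the arc $(s,x)$ if $S+x\in\cI_1$, the arc $(a,x)$ if $S+x-a\in\cI_1$, the arc $(x,a)$ if $S+x-a\in\cI_2$, and the arc $(x,t)$ if $S+x\in\cI_2$.
\end{definition}

\begin{lemma}[{see \cite{Cun86} and \cite[Section 41.2]{Sch03}}]\label{lem:aug}
If $G(S)$ has an $(s,t)$-path, then exchanging along a shortest one gives $S'\in\cI_1\cap\cI_2$ with $|S'|=|S|+1$ and $\spn_i(S)\subseteq\spn_i(S')$ for $i=1,2$. Otherwise, let $W_2$ be the set of elements reachable from $s$, and let $W_1=V\setminus W_2$. Then $W_i\subseteq\spn_i(S\cap W_i)$ for $i=1,2$.
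\end{lemma}

To see the inclusion of spans, note that only the first element $x$ of a shortest path lies outside $\spn_1(S)$. So $S'$ is a basis of $\spn_1(S+x)$, and the case $i=2$ is symmetric. On a stored ground set, the search needs only linear space, as arcs can be tested when needed.

\subsection*{Random Lengths}

\begin{definition}[Random lengths]
Let $Y$ be a set of items with distinct $\Lambda$-bit identifiers, and let $q\ge4$ be even. Draw a uniformly random polynomial of degree less than $q$ over $\mathrm{GF}(2^\Lambda)$. The \emph{length} $\ell(x)$ is the bit length of its value at $x$, read as an integer (zero has bit length $0$).
\end{definition}

The lengths are $q$-wise independent and can be stored in $O(q)$ words when $\Lambda=O(\log n)$. They satisfy $\Pr[\ell(x)\le i]=2^{i-\Lambda}$ for $0\le i\le\Lambda$.

\begin{lemma}[Few items are tight]\label{lem:few}
Let $\cJ$ be a fixed finite family of functions $Y\to\mathbb Z$. With probability at least $1-8|\cJ|2^{-q}$, every $j\in\cJ$ that satisfies $j(x)\le\ell(x)$ for all $x$ satisfies $j(x)=\ell(x)$ for at most $26q$ items.
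\end{lemma}

\begin{proof}
A sum $Z$ of $q$-wise independent indicators satisfies \cite[Lemma 2.3]{BR94}
\[
\Pr\big[|Z-\Ex Z|\ge a\big]\le 8\left(\frac{q\,\Ex Z+q^2}{a^2}\right)^{q/2}.
\]
Fix $j\in\cJ$. We may assume $j\le\Lambda$ everywhere, since otherwise $j\le\ell$ is impossible. Let $Z$ count the items with $\ell(x)\le j(x)$, and let $Z'$ count those with $\ell(x)<j(x)$. An item with $j(x)\ge1$ contributes twice as much to $\Ex Z$ as to $\Ex Z'$. The other items contribute at most $|Y|2^{-\Lambda}\le1$ in total. Hence $\Ex Z\le2\,\Ex Z'+1$.

The claim fails for $j$ only if $Z'=0$ and $Z>26q$. If $\Ex Z'\ge8q$, then $\Pr[Z'=0]\le8(1/8+1/64)^{q/2}\le8\cdot2^{-q}$. Otherwise $\Ex Z\le17q$, and $\Pr[Z>26q]\le8(18/81)^{q/2}\le8\cdot2^{-q}$. A union bound over $\cJ$ finishes the proof.
\end{proof}

\subsection*{Expander Decomposition}

\begin{lemma}[{see \cite{KVV04}}]\label{lem:exp}
There is $\kappa=\Omega(1/\log^2n)$ such that the vertices of any undirected multigraph of size $n^{O(1)}$ can be partitioned, in polynomial time and linear space, as follows. At most a quarter of the edges join different parts. For every part $C$ and every $Z\subseteq C$, at least $\kappa\min\{|Z|,|C\setminus Z|\}$ edges join $Z$ to $C\setminus Z$.
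\end{lemma}

This is the standard recursive spectral partition. One splits along a sweep cut, found by the power method, whenever its conductance is below $c/\log n$ for a small constant $c$. By Cheeger's inequality, the final parts have conductance $\Omega(1/\log^2n)$.

\section{Approximation Algorithm}\label{sec:approx}

We first treat the unweighted problem. The algorithm runs phases $\tau=0,1,2,\dots$, each taking one pass.

\subsection{Layers and Invariants}

\begin{definition}[Levels]\label{def:levels}
Let $S\in\cI_i$ have labels $p_i:S\to\mathbb Z_{\ge0}$, and put $S_{i,h}=\{a\in S:p_i(a)\ge h\}$. The \emph{level} $d_i(x)$ of $x\in V$ is the largest $h\ge1$ with $x\in\spn_i(S_{i,h})$, or $0$ if there is no such $h$.
\end{definition}

The level of $x$ can be computed by testing subsets of $S+x$. Since $S$ is independent, $d_i=p_i$ on $S$.

\begin{lemma}\label{lem:dual}
Every $I\in\cI_i$ satisfies $d_i(I)\le p_i(S)$.
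\end{lemma}
\begin{proof}
We have $d_i(I)=\sum_{h\ge1}|I\cap\spn_i(S_{i,h})|\le\sum_{h\ge1}|S_{i,h}|=p_i(S)$.
\end{proof}

Fix lengths $\ell:V\to\mathbb Z_{\ge0}$, which for now are arbitrary. The state consists of a common independent set $S$ and two labelings $p_1,p_2$ of it.

\begin{definition}[Phase invariants]
At the start of phase $\tau$:
\begin{itemize}
\item[(a)] $d_1(x)+d_2(x)+\ell(x)\ge\tau$ for every $x\in V$. We call $x$ \emph{tight} if equality holds.
\item[(b)] Every element of $S$ is tight.
\end{itemize}
\end{definition}

Both invariants hold for $\tau=0$ with $S=\emptyset$. By (b), all labels are at most $\tau$.

\subsection{A Phase in One Pass}

Let $H\supseteq S$ be the set of tight elements, and put $H_{i,h}=\{x\in H:d_i(x)=h\}$. Define two matroids on $H$ by
\[
\cN_i=\bigoplus_{h\ge0}\,(\cM_i/S_{i,h+1})\,\big|\,H_{i,h}\qquad(i=1,2).
\]
The set $S$ is independent in both. Independence in them can be tested once $H$ is stored.

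\begin{algorithm}[ht]
\caption{$\texttt{Phase}(\tau)$}
\begin{algorithmic}[1]
\State In one pass, store the set $H$ of tight elements.
\State Starting from $S$, augment in $(\cN_1,\cN_2)$ along shortest paths until none is left.
\State Let $S'$ be the result, and let $W_1,W_2$ be the partition of $H$ from Lemma~\ref{lem:aug}.
\State For $a\in S'$, set $p'_i(a)=d_i(a)+1$ if $a\in W_i$, and $p'_i(a)=d_i(a)$ otherwise.
\State Keep $(S',p'_1,p'_2)$ and discard the rest of $H$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:phase}
The set $S'$ belongs to $\cI_1\cap\cI_2$, and the new state satisfies the invariants for $\tau+1$.
\end{lemma}

\begin{proof}
Fix $i$, and put $S'_h=\{a\in S':d_i(a)\ge h\}$. For $h\ge1$, the set $S\cap H_{i,h}$ spans the $h$-th summand of $\cN_i$. Spans only grow under augmentation, so $S'\cap H_{i,h}$ is a basis of that summand.

We claim that $S'_h$ is an $\cM_i$-basis of $\spn_i(S_{i,h})$ for all $h\ge1$. This is trivial for $h>\tau$. Suppose that it holds for $h+1$. The set $S'\cap H_{i,h}$ is independent after contracting $S_{i,h+1}$, and $S'_{h+1}$ is an independent set with the same span as $S_{i,h+1}$. So their union $S'_h$ is independent. It lies in $\spn_i(S_{i,h})$, and it spans $S_{i,h+1}\cup H_{i,h}\supseteq S_{i,h}$. This proves the claim. The independence argument also applies to $h=0$, and gives $S'\in\cI_i$.

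Let $d'_i$ denote the new levels. All elements of $S'_h$ get labels at least $h$, so the claim gives $d'_i\ge d_i$ on all of $V$. Now let $x\in W_i\cap H_{i,h}$. By Lemma~\ref{lem:aug}, $x$ is spanned in the $h$-th summand by $S'\cap W_i\cap H_{i,h}$. Hence it is spanned in $\cM_i$ by that set together with $S'_{h+1}$. All these elements get labels at least $h+1$, so $d'_i(x)\ge d_i(x)+1$.

Thus $d_1+d_2$ increases on $H=W_1\cup W_2$ and decreases nowhere. Elements outside $H$ had slack at least $1$, so (a) holds. On $S'\subseteq H$ the increase is exactly $1$, so (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}, unweighted case]
Let $\Lambda=\lceil\log_2n\rceil$ and $T=\lceil\Lambda/\eps\rceil$. Draw random lengths with $q=\Theta(r\log n)$, and run $T$ phases.

A state $(\tau,S,p_1,p_2)$ determines the function $j=\tau-d_1-d_2$. Invariant (a) says that $j\le\ell$, and the tight elements are those with $j(x)=\ell(x)$. There are at most $(n+1)^r(T+1)^{2r+1}=n^{O(r)}$ possible states. So by Lemma~\ref{lem:few}, w.h.p.\ $|H|=O(r\log n)$ in every phase.

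Let $S^*$ be an optimal solution. At the end, the invariants and Lemma~\ref{lem:dual} give
\[
(T-\Lambda)\,r\le d_1(S^*)+d_2(S^*)\le p_1(S)+p_2(S)\le T\,|S|.\qedhere
\]
\end{proof}

\subsection{Adding Weights}

This subsection is not needed for the exact algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:approx}, weighted case]
Truncate both matroids to rank at most $2g$, which does not change the common independent sets. Find the largest weight $w_{\max}$, which we may assume is positive. Replace each weight $w(x)$ by $\lfloor 2g\,w(x)/(\eps w_{\max})\rfloor$, and skip elements whose weight becomes zero. This loses at most an $\eps$ fraction of the optimum. The weights are now integers in $[1,W]$ with $W=n^{O(1)}$.

We keep two labeled sets $S_1\in\cI_1$ and $S_2\in\cI_2$, initially empty, with levels $d_1,d_2$ as in Definition~\ref{def:levels}. With $\ell$ and $T$ as before, the invariant at the start of round $\tau$ is
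\[
d_1(x)+d_2(x)\ge(\tau-\ell(x))\,w(x)\qquad\text{for all }x.
\]
Equivalently, $j\le\ell$ for $j(x)=\tau-\lfloor(d_1(x)+d_2(x))/w(x)\rfloor$. In round $\tau$ we store $H=\{x:j(x)=\ell(x)\}$. Elements outside $H$ already satisfy the invariant for $\tau+1$.

In memory, run $W$ phases on the ground set $H$, starting from the empty set, with the lengths $W-w(x)$. By Lemma~\ref{lem:phase}, this gives a common independent set $J_\tau$ and levels $w_1,w_2$ such that $w_1+w_2\ge w$ on $H$, with equality on $J_\tau$. Put $w_i=0$ outside $H$. Let $S'_i$ be a maximum-weight basis of $S_i\cup H$ in $\cM_i$ under $d_i+w_i$, and label it by $p'_i=d_i+w_i$.

Each element of $S_i\cup H$ is spanned by the elements of $S'_i$ that are at least as heavy. Hence $d'_i\ge d_i$ everywhere and $d'_i\ge d_i+w_i$ on $H$, which restores the invariant. Labels never exceed $TW$, so there are again $n^{O(r)}$ states, and w.h.p.\ $|H|=O(r\log n)$ throughout.

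Two applications of Lemma~\ref{lem:dual} give $p'_i(S'_i)\le p_i(S_i)+w_i(J_\tau)$. After $T$ rounds, an optimal solution $S^*$ therefore satisfies
\[
(T-\Lambda)\,w(S^*)\le p_1(S_1)+p_2(S_2)\le\sum_{\tau<T}w(J_\tau).
\]
The best $J_\tau$ is a $(1-\eps)^2$-approximation for the original weights. Running with $\eps/2$ proves the theorem.
\end{proof}

\section{Finding One of Many Disjoint Paths}\label{sec:path}

This section is about directed graphs only. We prove the following.

\begin{lemma}\label{lem:path}
Let $G=(U,E)$ be a loopless digraph on $N\le n$ vertices, given as a stream of at most $n^3$ arcs with repetitions allowed. Let $A,B\subseteq U$ be given, and let $k$ be the (unknown) maximum number of vertex-disjoint paths from $A$ to $B$. There is an algorithm that w.h.p.\ finds one such path or correctly reports that $k=0$, using $O(\sqrt{N/(k+1)}\,\log^{9/2}n)$ passes and $O(N\log^4n)$ words. Every arc of the path is one that the algorithm stored from the stream.
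\end{lemma}

We may assume that $A$ and $B$ are nonempty and disjoint. In this section, a \emph{path} always goes from $A$ to $B$. With $\kappa$ from Lemma~\ref{lem:exp}, we fix
\[
\Lambda=\lceil\log_2N^2\rceil,\qquad m=\lfloor3\log_2n\rfloor+1,\qquad M=\Theta(N\log^2n),\qquad R=2N+\frac{12m^2M}{\kappa},
\]
where the constant in $M$ is sufficiently large. Note that $R=O(N\log^6n)$.

\subsection{Certificates and Frames}

Let $\cY$ be the set of $y\in[0,1]^U$ that are $0$ on $A$ and $1$ on $B$. For an arc $e=(u,v)$, write $\partial_ey=y(v)-y(u)$ and $\phi(e)=\phi(u)+\phi(v)$.

\begin{definition}[Certificate]
A \emph{certificate} is a pair $(y,\phi)\in\cY\times\mathbb R_{\ge0}^U$ such that the \emph{slack} $s_e=\phi(e)-\partial_ey$ is nonnegative for every $e\in E$. Its \emph{cost} is $\phi(U)$.
\end{definition}

The values $\partial_ey$ sum to $1$ along a path, so its vertices have total $\phi$-value at least $1/2$. Thus
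\begin{equation}\label{eq:weak}
\text{every certificate has cost at least }k/2.
\end{equation}

\begin{definition}[Frame]
A \emph{frame} is a certificate together with a family of \emph{clusters} $C\subseteq U$, each with a \emph{width} $\lambda_C>0$. Every arc $e$ must have both ends in some cluster $C$ with $\lambda_C\le s_e$. The \emph{norm} of the frame is given by
\[
\|x\|^2=\sum_{v\in U}x(v)^2+\sum_C\frac1{\lambda_C}\sum_{v\in C}\big(x(v)-\bar x_C\big)^2,
\]
where $\bar x_C$ is the mean of $x$ on $C$. We write $\langle\cdot,\cdot\rangle$ for the corresponding inner product.
\end{definition}

The algorithm runs in stages with \emph{budgets} $K=N,N/2,N/4,\dots$, and ends after the first stage with $K<1$. A stage receives a frame and builds a new one, aiming to lower the cost from $K$ to $K/2$. The first frame has $y=\mathbf 1_B$ and $\phi\equiv1$, and its only cluster is $U$, with width $1$. In all our frames, the clusters have total size $O(N\log^2n)$ and widths at least $n^{-O(1)}$.

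Across the stages, the algorithm collects a set $F$ of arcs. If $F$ contains no path, we analyze the algorithm against the cut defined by $F$.

\begin{definition}[Witness]
A vector $\chi\in\cY\cap\{0,1\}^U$ is a \emph{witness} for a set of arcs if $\partial_e\chi\le0$ for every arc $e$ in the set.
\end{definition}

An arc set without a path has a witness, namely the indicator of the vertices not reachable from $A$.

\subsection{Improving a Certificate}

Fix a stage with budget $K$, and let its input frame have certificate $(y,\phi)$ and slacks $s_e>0$. Put
\[
\mu=\frac K{16N},\qquad T=\Big\lceil20\sqrt{R\Lambda/K}\,\Big\rceil,\qquad h=\frac T{8\Lambda}.
\]
The procedure $\texttt{Improve}(Q)$ takes a stored multiset $Q$ of at most $M$ arcs. It computes a cheaper certificate in which the arcs of $Q$ that cross a witness tend to have large slack. For this second goal we use the convex barrier $b$ defined by $b(0)=0$ and $b'(a)=1/(\mu+\max\{0,-a\})$.

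Between passes, the procedure performs a proximal step. We state it with explicit tolerances, so that no exact real arithmetic is needed.

\begin{lemma}[Proximal step]\label{lem:step}
Let $z\in[0,1]^U$, and let $H$ be a stored set of arcs that includes those of $Q$ and contains no path. In polynomial time and space linear in the stored data, one can compute $z'\in\cY$ and $f\in\mathbb R_{\ge0}^H$ such that $\partial_ez'\le\mu$ for all $e\in H$, and
\begin{equation}\label{eq:step}
\langle z'-z,z'-u\rangle+\frac R{MT}\sum_{e\in Q}b'(\partial_ez')\,\partial_e(z'-u)\le\sum_{e\in H}f_e\,\partial_eu+\frac RT\qquad\text{for all }u\in\cY.
\end{equation}
The entries of $z'$ and $f$ are fixed-point numbers with $O(\log n)$ bits.
\end{lemma}

\begin{proof}
For an integer $\Gamma=n^{O(1)}$ chosen below, let
\[
P(x)=\tfrac12\|x-z\|^2+\frac R{MT}\sum_{e\in Q}b(\partial_ex),\qquad
P_\Gamma(x)=P(x)+\frac\Gamma2\sum_{e\in H}\max\{0,\partial_ex\}^2.
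\]
In the standard Euclidean norm, $P_\Gamma$ is $1$-strongly convex. On the box $\cY$, its gradient has norm and Lipschitz constant $n^{O(1)}$. So projected gradient descent with $O(\log n)$-bit numbers gets within any prescribed inverse-polynomial distance of the minimizer over $\cY$ in polynomial time. By first-order optimality of the minimizer, a sufficiently close $z'\in\cY$ satisfies $\nabla P_\Gamma(z')\cdot(z'-u)\le R/T$ for all $u\in\cY$. With $f_e=\Gamma\max\{0,\partial_ez'\}$, this reads
\[
\nabla P(z')\cdot(z'-u)+\Gamma\sum_{e\in H}\max\{0,\partial_ez'\}^2\le\sum_{e\in H}f_e\,\partial_eu+\frac RT.
\]
Dropping the second term gives \eqref{eq:step}. Taking $u$ to be a witness for $H$ shows that the second term is at most $\max_{x\in\cY}\|\nabla P(x)\|_1+R/T$. This bound is $n^{O(1)}$ and does not depend on $\Gamma$. So a polynomially large $\Gamma$ forces $\partial_ez'\le\mu$ on $H$.
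\end{proof}

\begin{algorithm}[ht]
\caption{$\texttt{Improve}(Q)$}
\begin{algorithmic}[1]
\State Draw fresh random lengths $\ell$ for the ordered pairs of vertices, with $q=\Theta(N\log n)$.
\State $X_0,z_0,\Phi_0\gets0\in\mathbb R^U$.
\For{$t=0,\dots,T-1$}
\State In one pass, store the set $H_t$ consisting of $Q$ and all arcs $e$ with
\Statex \hspace{5em}$\partial_e(X_t+z_t)>\Phi_t(e)+h\,(\ell(e)-1)\,s_e$.
\If{$H_t$ contains a path} output it and halt. \EndIf
\State Apply Lemma~\ref{lem:step} to $z_t$ and $H_t$, obtaining $z_{t+1}$ and $f^t$.
\State $\Delta_t\gets z_{t+1}-z_t$.
\State $\psi_t(v)\gets\mu+\frac2h\sum_{C\ni v}\lambda_C^{-1}(\Delta_t(v)-\bar\Delta_{t,C})^2$, rounded up to a multiple of $\mu$.
\State $X_{t+1}\gets X_t+z_{t+1}$ and $\Phi_{t+1}\gets\Phi_t+\psi_t$.
\State Add $f^t$ to a running total $f$, compress $f$, and discard $H_t$.
\EndFor
\State Add $Q$ and the support of $f$ to $F$.
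\State \Return $y'=\frac89\big(X_T/T+y/8\big)$ and $\phi'=\frac89\big(\Phi_T/T+\phi/8\big)$.
\end{algorithmic}
\end{algorithm}

\paragraph{Compression.}
While the support of $f$ contains a cycle (ignoring directions), push flow around that cycle until some arc drops to zero. Push in a direction that does not increase $\sum_ef_e$. This keeps $f$ nonnegative and its entries $O(\log n)$ bits long. It preserves the linear map $u\mapsto\sum_ef_e\partial_eu$, and it leaves fewer than $N$ arcs in the support.

\begin{lemma}\label{lem:inv}
For every $t$ and every $e\in E$,
\begin{equation}\label{eq:inv}
\max\big\{\partial_eX_t,\ \partial_e(X_t+z_t)\big\}\le\Phi_t(e)+h\,\ell(e)\,s_e.
\end{equation}
Consequently $(y',\phi')$ is a certificate, and w.h.p.\ $|H_t|\le M+O(N\log n)$ for all $t$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:inv} holds for $t=0$. Assume that it holds for $t$.

If $e\in H_t$, then $\partial_ez_{t+1}\le\mu$. Both $\partial_eX_{t+1}$ and $\partial_e(X_{t+1}+z_{t+1})$ are then at most $\partial_eX_t+2\mu$, and $\psi_t(e)\ge2\mu$ covers the increase.

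If $e\notin H_t$, then $\partial_e(X_t+z_t)$ is at least $hs_e$ below the bound. We have $X_{t+1}=X_t+z_t+\Delta_t$ and $X_{t+1}+z_{t+1}=X_t+z_t+2\Delta_t$. So it suffices to show $2|\partial_e\Delta_t|\le hs_e+\psi_t(e)$. Take a cluster $C$ that contains both ends of $e$ and has $\lambda_C\le s_e$. For each end $v$,
\[
2\,|\Delta_t(v)-\bar\Delta_{t,C}|\le\frac{h\lambda_C}2+\frac{2\,(\Delta_t(v)-\bar\Delta_{t,C})^2}{h\lambda_C}.
\]
Adding the two inequalities gives the required bound.

The vector $y'$ is a convex combination of $z_1,\dots,z_T$ and $y$, so it lies in $\cY$. The new slack is
\begin{equation}\label{eq:slack}
s'_e=\frac89\left(\frac{\Phi_T(e)-\partial_eX_T}T+\frac{s_e}8\right).
\end{equation}
It is nonnegative by \eqref{eq:inv}, since $h\,\ell(e)\le T/8$.

Finally, put $j(e)=\lceil(\partial_e(X_t+z_t)-\Phi_t(e))/(hs_e)\rceil$. Then $j\le\ell$ on $E$ by \eqref{eq:inv}, and every arc of $H_t$ outside $Q$ has $j(e)=\ell(e)$. The frame is fixed before $\ell$ is drawn, and $(X_t+z_t,\Phi_t)$ is described by $O(N\log n)$ bits. So Lemma~\ref{lem:few} applies with $|\cJ|=2^{O(N\log n)}$.
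\end{proof}

For $e\in Q$, define $\sigma_e=\mu-\partial_eX_T/(2T)$. Such an arc has $-1\le\partial_ez_t\le\mu$ for all $t\ge1$, and $\Phi_T(e)\ge2\mu T$. With \eqref{eq:slack}, this gives
\begin{equation}\label{eq:sigma}
\mu/2\le\sigma_e\le\min\{1,s'_e\}\qquad(e\in Q).
\end{equation}

\begin{lemma}\label{lem:improve}
Suppose that $\texttt{Improve}(Q)$ returns, and let $\chi$ be a witness for the arcs that it adds to $F$. If $\phi(U)\le K$ and $\|\chi\|^2\le R$, then
\[
\phi'(U)\le K/2\qquad\text{and}\qquad\sum_{e\in Q}\frac{|\partial_e\chi|}{\sigma_e}\le6M.
\]
\end{lemma}

\begin{proof}
We sum \eqref{eq:step} over the $T$ steps with $u=\chi$, and treat its terms one at a time.

For the first term,
\[
\langle\Delta_t,z_{t+1}-\chi\rangle=\tfrac12\big(\|\Delta_t\|^2+\|z_{t+1}-\chi\|^2-\|z_t-\chi\|^2\big).
\]
As $z_0=0$, these sum to at least $\frac12\sum_t\|\Delta_t\|^2-R/2$.

For the barrier term, let $e\in Q$ and $a=\partial_ez_{t+1}\le\mu$. Then $a\,b'(a)\ge-1$ and $b'(a)\ge1/(2\mu-a)$. Also $-\partial_e\chi=|\partial_e\chi|$. The mean of $2\mu-a$ over the steps is $2\sigma_e$. By convexity of $1/x$ and $|Q|\le M$, the barrier terms sum to at least
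\[
-R+\frac RM\sum_{e\in Q}\frac{|\partial_e\chi|}{2\sigma_e}.
\]

On the right side, $\chi$ need not be a witness for any single $H_t$. However, compression preserves the total, so $\sum_t\sum_ef^t_e\,\partial_e\chi=\sum_ef_e\,\partial_e\chi\le0$. The right sides thus sum to at most $R$. Altogether,
\[
\frac12\sum_t\|\Delta_t\|^2+\frac RM\sum_{e\in Q}\frac{|\partial_e\chi|}{2\sigma_e}\le3R.
\]
This proves the second claim, and shows that $\sum_t\|\Delta_t\|^2\le6R$. Since $\psi_t(U)\le2\mu N+2\|\Delta_t\|^2/h$,
\[
\phi'(U)\le\frac{\Phi_T(U)}T+\frac K8\le2\mu N+\frac{96R\Lambda}{T^2}+\frac K8\le\frac K8+\frac K4+\frac K8.\qedhere
\]
\end{proof}

\subsection{Building the Next Frame}

A stage calls $\texttt{Improve}$ in each of $m$ rounds, and each round also produces clusters. Say that a round \emph{covers} an arc $e$ if both ends of $e$ lie in one part of a partition $\mathcal P_\lambda$ of that round, for some $\lambda\le s'_e$. Here $s'_e$ is the slack in the certificate of that round. This condition can be checked when $e$ arrives.

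\begin{algorithm}[ht]
\caption{$\texttt{Stage}(K)$}
\begin{algorithmic}[1]
\For{each of $m$ rounds}
\State In one pass, draw $M$ independent uniform samples $Q$ from the stream entries
\Statex \hspace{3em}not yet covered in this stage. If there are none, let $Q=\emptyset$.
\State Run $\texttt{Improve}(Q)$ on the input frame.
\For{each power of two $\lambda\in[\mu/4,1]$}
\State Apply Lemma~\ref{lem:exp} to $Q_\lambda=\{e\in Q:\lambda\le\sigma_e<2\lambda\}$, obtaining a partition $\mathcal P_\lambda$ of $U$.
\State Make each part of $\mathcal P_\lambda$ a new cluster, of width $\lambda/m$.
\EndFor
\EndFor
\If{$F$ contains a path} output it and halt. \EndIf
\State \Return the average of the $m$ certificates, together with all the new clusters.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:frame}
W.h.p., $\texttt{Stage}(K)$ outputs a path or returns a frame.
\end{lemma}

\begin{proof}
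Consider a round that starts with some entries uncovered. By \eqref{eq:sigma} and Lemma~\ref{lem:exp}, the round covers at least three quarters of its sample $Q$.

Given the input frame, the set of arcs that the round covers is determined by $X_T$, $\Phi_T$ and $O(\log n)$ partitions of $U$. So there are $2^{O(N\log^2n)}$ possibilities for this set. Fix one that contains less than half of the uncovered entries. By Hoeffding's inequality, it contains three quarters of the sample with probability at most $e^{-M/8}$. By a union bound, w.h.p.\ the round covers at least half of the uncovered entries.

As $2^m>n^3$, every arc $e$ is covered in some round. It then lies in a cluster of width $\lambda/m\le s'_e/m$. Its slack is nonnegative in the other $m-1$ certificates, so its slack in the average is at least $s'_e/m$.
\end{proof}

\begin{lemma}\label{lem:stage}
Suppose that $\texttt{Stage}(K)$ returns a frame, and let $\chi$ be a witness for the arcs that it adds to $F$. If the input frame has cost at most $K$ and $\|\chi\|^2\le R$, then the returned frame has cost at most $K/2$, and $\|\chi\|^2\le R$ in its norm as well.
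\end{lemma}

\begin{proof}
The bound on the cost follows from Lemma~\ref{lem:improve}. For the norm, consider a part $C\in\mathcal P_\lambda$, and let $Z=\{v\in C:\chi(v)=1\}$. By Lemma~\ref{lem:exp},
\[
\sum_{v\in C}(\chi(v)-\bar\chi_C)^2=\frac{|Z|\,|C\setminus Z|}{|C|}\le\min\{|Z|,|C\setminus Z|\}\le\frac1\kappa\sum_{e\in Q_\lambda\text{ inside }C}|\partial_e\chi|.
\]
The cluster $C$ has inverse width $m/\lambda$, which is at most $2m/\sigma_e$ for $e\in Q_\lambda$. By Lemma~\ref{lem:improve}, the clusters of one round therefore contribute at most
\[
\frac{2m}\kappa\sum_{e\in Q}\frac{|\partial_e\chi|}{\sigma_e}\le\frac{12mM}\kappa
\]
to the squared norm. There are $m$ rounds, and $\sum_v\chi(v)^2\le N$. The total is at most $R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
Start with $F=\emptyset$ and run the stages. If the last one ends without a path, report $k=0$. W.h.p.\ the conclusions of Lemmas~\ref{lem:inv} and~\ref{lem:frame} hold in all calls.

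Suppose that the stage with budget $K$ ends without a path. Then the current $F$ has a witness $\chi$, and this one vector is a witness for the arcs added in every stage so far. The first frame has cost $N$, and $\|\chi\|^2\le2N\le R$ in its norm. Applying Lemma~\ref{lem:stage} to each stage in turn shows that the current certificate has cost at most $K/2$. By \eqref{eq:weak}, $k\le K$.

So a report of $k=0$ is correct, and every stage that is started has budget $K\ge\max\{k,1\}/2$. A stage takes $m(T+1)=O(\sqrt{N/K}\log^{9/2}n)$ passes. The sum over the stages is geometric, which gives the bound on passes.

It remains to bound the memory. The set $F$ receives $O(M)$ arcs in each of $O(\log^2n)$ rounds, so $|F|=O(N\log^4n)$. The entries of the certificates are polynomially bounded, and their common denominator grows by a factor $n^{O(1)}$ per stage. Each entry thus takes $O(\log n)$ words. The certificates, clusters, sample and stored arcs of a stage take $O(N\log^2n)$ words in total.
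\end{proof}

\section{Exact Matroid Intersection}\label{sec:exact}

The exchange graph has $n+2$ vertices, which is too many for Lemma~\ref{lem:path}. So we once more keep only the side $S$. Let $D(S)$ be the digraph on $S$ with an arc $(a,a')$, for $a\ne a'$, whenever $G(S)$ has a path $(a,x,a')$. Let $A$ be the set of $a\in S$ with a path $(s,x,a)$, and let $B$ be the set of $a\in S$ with a path $(a,x,t)$. In each case we call $x$ a \emph{tag}.

One pass finds $A$ and $B$, with a tag for each member. When an element $x$ arrives, we can list the arcs that it tags by testing subsets of $S+x$. A pass over $V$ thus simulates a pass over a stream of at most $n^3$ arcs of $D(S)$. Whenever an arc is stored, we store its tag with it.

The next lemma is a form of Cunningham's bound on disjoint augmenting paths \cite{Cun86}.

\begin{lemma}\label{lem:disjoint}
If $S$ is an inclusion-wise maximal common independent set, then $D(S)$ has $r-|S|$ vertex-disjoint paths from $A$ to $B$.
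\end{lemma}

\begin{proof}
By Menger's theorem, it suffices to show that every $Z\subseteq S$ meeting all such paths has $|Z|\ge r-|S|$. Let $P$ be the set of vertices reachable from $A\setminus Z$ in $D(S)-Z$. Then $P\cap B=\emptyset$. Put $P'=S\setminus(P\cup Z)$.

Suppose that some $x$ lies in neither $\spn_1(S\setminus P)$ nor $\spn_2(P\cup Z)$. Then $x\notin S$, and $G(S)$ has an arc into $x$ from $P+s$ and an arc from $x$ into $P'+t$. A path $(s,x,t)$ contradicts the maximality of $S$. A path $(a,x,t)$ with $a\in P$ contradicts $P\cap B=\emptyset$. In the other two cases, a vertex of $P'$ would be reachable from $A\setminus Z$ in $D(S)-Z$.

So the two spans cover $V$, and $r\le|S\setminus P|+|P\cup Z|=|S|+|Z|$.
\end{proof}

\begin{algorithm}[ht]
\caption{Exact Semi-Streaming Matroid Intersection}\label{alg:exact}
\begin{algorithmic}[1]
\State Obtain $S$ from Theorem~\ref{thm:approx} with $\eps=g^{-2/3}$.
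\Loop
\State In one pass, compute $A$ and $B$, and look for $x\notin S$ with $S+x\in\cI_1\cap\cI_2$.
\If{such an $x$ exists} $S\gets S+x$.
\Else
\State Run Lemma~\ref{lem:path} on $D(S)$. If it reports that there is no path, \Return $S$.
\State Let $V'$ consist of $S$ and the tags of the path's arcs and of its two ends.
\State Augment $S$ along a shortest $(s,t)$-path in the matroids restricted to $V'$.
\EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Algorithm~\ref{alg:exact} makes $O(r)$ calls to randomized subroutines, and w.h.p.\ all of them succeed.

\emph{Correctness.} A path of $D(S)$ from $A$ to $B$, together with its tags, forms an $(s,t)$-walk in the exchange graph restricted to $V'$. So the last line enlarges $S$, by Lemma~\ref{lem:aug}. If there is no path, then $|S|=r$ by Lemma~\ref{lem:disjoint}.

\emph{Memory.} We have $|V'|=O(r)$. Each subroutine uses $O(r\log^4n)$ words, which are reused between calls.

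\emph{Passes.} Line~1 takes $O(r^{2/3}\log n)$ passes and leaves $r-|S|\le k_0$, where $k_0=\lceil\eps r\rceil=O(r^{1/3})$. By Lemmas~\ref{lem:path} and~\ref{lem:disjoint}, an iteration with $r-|S|=k$ takes $O(\sqrt{r/(k+1)}\log^{9/2}n)$ passes. Each value of $k$ occurs at most once, so the loop takes
\[
\sum_{k=0}^{k_0}O\Big(\sqrt{r/(k+1)}\,\log^{9/2}n\Big)=O\big(\sqrt{rk_0}\,\log^{9/2}n\big)=O\big(r^{2/3}\log^{9/2}n\big)
\]
passes.
\end{proof}

\begin{remark}
We do not claim that the exponent $2/3$ is optimal. A $(1-\eps)$-approximation for general matroids with $\tO(1/\sqrt\eps)$ passes and $\tO(r)$ words would lower it to $1/2$. Our methods also leave open the exact weighted problem, and whether a deterministic algorithm can use a sublinear number of passes.
\end{remark}

\begin{thebibliography}{BvdBMN21}

\bibitem[AJJST22]{AJJST22}
S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford, and K.~Tian.
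Semi-streaming bipartite matching in fewer passes and optimal space.
In \emph{SODA}, 2022.

\bibitem[Ass24]{Ass24}
S.~Assadi.
A simple $(1-\eps)$-approximation semi-streaming algorithm for maximum (weighted) matching.
In \emph{SOSA}, 2024.

\bibitem[Bli21]{Bli21}
J.~Blikstad.
Breaking $O(nr)$ for matroid intersection.
In \emph{ICALP}, 2021. arXiv:2105.05673.

\bibitem[BR94]{BR94}
M.~Bellare and J.~Rompel.
Randomness-efficient oblivious sampling.
In \emph{FOCS}, 1994.

\bibitem[BT25]{BT25}
J.~Blikstad and T.-W. Tu.
Efficient matroid intersection via a batch-update auction algorithm.
In \emph{SOSA}, 2025. arXiv:2410.14901.

\bibitem[BvdBMN21]{BBMN21}
J.~Blikstad, J.~van~den Brand, S.~Mukhopadhyay, and D.~Nanongkai.
Breaking the quadratic barrier for matroid intersection.
In \emph{STOC}, 2021.

\bibitem[Cla95]{Cla95}
K.~L. Clarkson.
Las Vegas algorithms for linear and integer programming when the dimension is small.
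\emph{J. ACM}, 42(2):488--499, 1995.

\bibitem[Cun86]{Cun86}
W.~H. Cunningham.
Improved bounds for matroid partition and intersection algorithms.
\emph{SIAM J. Comput.}, 15(4):948--957, 1986.

\bibitem[Fra81]{Fra81}
A.~Frank.
A weighted matroid intersection algorithm.
\emph{J. Algorithms}, 2(4):328--336, 1981.

\bibitem[GJS21]{GJS21}
P.~Garg, L.~Jordan, and O.~Svensson.
Semi-streaming algorithms for submodular matroid intersection.
In \emph{IPCO}, 2021.

\bibitem[HK26]{HK26}
C.-C. Huang and Y.~Kobayashi.
Auction-based algorithms for matroid intersection: Near-linear query complexity and constant-pass semi-streaming.
arXiv:2609.38685, 2026.

\bibitem[HKK16]{HKK16}
C.-C. Huang, N.~Kakimura, and N.~Kamiyama.
Exact and approximation algorithms for weighted matroid intersection.
In \emph{SODA}, 2016.

\bibitem[JLS19]{JLS19}
A.~Jambulapati, Y.~P. Liu, and A.~Sidford.
Parallel reachability in almost linear work and square root depth.
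In \emph{FOCS}, 2019.

\bibitem[KVV04]{KVV04}
R.~Kannan, S.~Vempala, and A.~Vetta.
On clusterings: Good, bad and spectral.
\emph{J. ACM}, 51(3):497--515, 2004.

\bibitem[MPX13]{MPX13}
G.~L. Miller, R.~Peng, and S.~C. Xu.
Parallel graph decompositions using random shifts.
In \emph{SPAA}, 2013.

\bibitem[Qua24]{Qua24}
K.~Quanrud.
Adaptive sparsification for matroid intersection.
In \emph{ICALP}, 2024.

\bibitem[RS13]{RS13}
A.~Rakhlin and K.~Sridharan.
Optimization, learning, and games with predictable sequences.
In \emph{NIPS}, 2013.

\bibitem[Sch03]{Sch03}
A.~Schrijver.
\emph{Combinatorial Optimization: Polyhedra and Efficiency}.
Springer, 2003.

\bibitem[Ter25]{Ter25}
T.~Terao.
Deterministic $(2/3-\eps)$-approximation of matroid intersection using nearly-linear independence-oracle queries.
In \emph{WADS}, 2025.

\end{thebibliography}

\end{document}
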